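\documentclass[12pt,a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{mtheorem}[theorem]{Main Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\cl}{cl}

\title{Hilbert's Tenth Problem for function fields over non-closed fields in characteristic zero}
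\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a field of characteristic zero which is neither algebraically closed nor real closed.
We prove that Hilbert's Tenth Problem has a negative answer for all function fields over $K$ in each of the following cases:
$K$ contains $\bar{\Q}$;
its absolute Galois group has an infinite, finitely generated Sylow subgroup;
$K$ has a valuation with non-divisible value group;
$K(\sqrt{-1})$ has a finite extension of degree divisible by $2$ or $3$.
We assume neither largeness nor any condition on cohomological dimension.
For fields containing $\bar{\Q}$, this answers a question of Daans.
\end{abstract}

\section{Introduction}

Hilbert asked for a procedure which decides whether a polynomial equation can be solved in integers.
Completing work of Davis, Putnam and Robinson, Matiyasevich \cite{Mat} proved that every recursively enumerable subset of $\Z^n$ is diophantine, so there is no such procedure.
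One can ask the same question about solutions in a field $F$, for equations over a finitely generated subfield $\calL_0$.
We call this Hilbert's Tenth Problem (HTP) for $F$ with coefficients in $\calL_0$.

In this paper $F$ is a \emph{function field}, that is, a finitely generated transcendental extension, of a field $K$ of characteristic zero.
Demeyer \cite{Dem} constructed a diophantine model of $\Z$ over $F$ when $K$ has a valuation with three properties:
the residue characteristic is zero, the value group is not $2$-divisible, and the residue field has the same finite $2$-cohomological dimension as a maximal subfield of the valuation ring.

Main Theorem~\ref{main2} gives the same conclusion as soon as the value group is not divisible, and it applies to wide classes of fields without any reference to a valuation.
In particular, it covers \emph{every field containing $\bar{\Q}$ which is not algebraically closed}, and every field whose absolute Galois group is infinite and procyclic.

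Negative answers to HTP were known in the following cases.
Real function fields were treated by Denef \cite{Den78} and Moret-Bailly \cite{MB}.
Function fields over subfields of $p$-adic fields with $p$ odd were treated by Kim and Roush \cite{KR95}, Moret-Bailly \cite{MB} and Eisentr\"ager \cite{Eis07}.
Complex function fields in two or more variables were treated in \cite{KR92} and \cite{Eis04}.
After Demeyer's paper, Becher, Daans and Dittmann \cite{BDD} dealt with large fields $K$ such that $K(\sqrt{-1})$ has an extension of even degree.
Daans \cite{Daa} extended this to all large $K$ such that $K(\sqrt{-1})$ is not algebraically closed.
He asked whether HTP for $K(Z)$ with coefficients in $K_0(Z)$ has a negative answer whenever $K_0 \subseteq K$ is finitely generated and $\bar{K}_0 \not\subseteq K$.
Corollary~\ref{daans} answers this for all $K \supseteq \bar{\Q}$.

We do not settle the question for all $K$; the remaining case is described at the end of Section~\ref{sec-cond}.
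We also prove nothing about curves over algebraically closed or real closed fields.

The model of $\Z$ consists of constant points on an elliptic curve with complex multiplication.
To define it, we evaluate endomorphisms of prime degree at two fixed places.
This does not require a diophantine definition of a valuation ring.
It only requires a test for the valuations of certain functions whose zeros form a coset of a finite subgroup (Section~\ref{sec-main1}).
Section~\ref{sec-cond} constructs such tests.
Extensions of degree $2$ and $3$ can be used to twist the curve, but larger primes need other ideas.
One of our tests is built from a curve with \emph{finitely} many rational points, so it works when largeness fails.
Another comes from Ramsey theory.

Some ingredients have precedents.
Splitting conditions on division values of elliptic curves appear in work of Pheidas \cite{Phe} and of Cornelissen and Zahidi \cite{CZ}.
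Bhargava and Burungale \cite{BB} use twists of a curve with complex multiplication to model its endomorphism ring over number fields.
Im and Larsen \cite{IL} used Ramsey theory to find points over fields with finitely generated Galois group.

\section{Preliminaries}

All fields have characteristic zero, except possibly residue fields of valuations.
We write $G_k$ for the absolute Galois group of $k$.

\subsection{Diophantine sets and diophantine models}\label{sec-dioph}

A subset of $F^n$ is \emph{diophantine} if it is defined by an existential formula with parameters in $F$.
A \emph{diophantine model} of a ring over $F$ is an injection of that ring into some $F^n$ such that the image and the graphs of addition and multiplication are diophantine.
A model of $\Z$ involves finitely many parameters.
It therefore gives a negative answer to HTP for some finitely generated coefficient field (see \cite[Section~2.1]{Dem}).

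A finite extension of $F$ can be identified with a power of $F$ by choosing a basis.
Hence a model over a finite extension gives a model over $F$.

The statement that a system of equations has a solution in some extension of $F$ of degree at most $D$ and prime to $p$ is diophantine.
Indeed, it is equivalent to solvability in $F[X]/(g)$ for some monic $g$ of such a degree, because $g$ has an irreducible factor of degree prime to $p$.

\subsection{Norms and symbols}\label{sec-norms}

Let $p$ be a prime.
A norm from an unramified extension of $K((t))$ of degree divisible by $p$ has valuation divisible by $p$.
This applies to the extension generated by $a^{1/p}$, if $a \in K$ is not a $p$-th power.

If a field $L$ contains $\mu_p$, we write $(x,y)$ for the Brauer class of the symbol algebra of degree $p$.
We use the following facts (see \cite{GS}).
The symbol is bimultiplicative and antisymmetric.
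It is trivial if and only if $x$ is a norm from $L[Y]/(Y^p-y)$.
A non-trivial symbol stays non-trivial over extensions of degree prime to $p$.
By Faddeev's exact sequence, a symbol over $L(\tau)$ is trivial if all its residues are trivial and it splits over $L((1/\tau))$.

\subsection{Large fields and odd fields}\label{sec-odd}

A field is \emph{large} if every smooth curve with a rational point has infinitely many.
Finite extensions of large fields are large \cite{Pop}.
We call a field \emph{odd} if all its finite extensions have odd degree.

If $p$ divides the degree of a finite extension of $k$, then by Kummer theory some finite extension of $k$ has an element which is not a $p$-th power.
If moreover $\sqrt{-1} \in k$, then the Sylow $p$-subgroups of $G_k$ are infinite, by the theorem of Artin and Schreier.

\begin{lemma}\label{pencil}
Let $k$ be a field which is not large, and let $a \in k^*$.
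For every sufficiently large $m$ there is a monic $h(t,X) \in k(t)[X]$, with coefficients regular at $t=0$, such that
\begin{enumerate}
\item $h(0,X) = X(X^m-a)$;
\item for all but finitely many $c \in k$, the polynomial $h(c,X)$ has no root in $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a smooth projective geometrically connected curve $\Gamma$ with $\Gamma(k)$ finite, and a point $\gamma_0 \in \Gamma(k)$.
For large $m$ there are $x,y \in k(\Gamma)$ with polar divisors $m\gamma_0$ and $(m+1)\gamma_0$.
Then $s = x/y$ is a local parameter at $\gamma_0$.
After dividing $x$ and $y$ by a common constant, we have
$$ w(s) := s^m x = s^{m+1} y \in 1 + s\,k[[s]]. $$
The function $g = 1 - a t^m x - t^{m+2} y$ on $\Gamma_{k(t)}$ has degree $m+1$.
Under the substitution $s = tz$, the equation $g=0$ becomes
$$ z^{m+1} = (az+t)\,w(tz). $$
By Hensel's Lemma, each root of $X(X^m-a)$ lifts to a solution $z_i \in \bar{k}[[t]]$, and clearly $z_i \neq 0$.
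This gives $m+1$ distinct zeros of $g$, hence all of them.
Therefore $h = \prod_i (X-z_i)$ lies in $k(t)[X]$, and it has the first property.

Since $s$ separates the zeros of $g$, the zero scheme of $g$ is isomorphic to the spectrum of $k(t)[X]/(h)$.
So for almost all $c \in k$, a root of $h(c,X)$ in $k$ gives a point $\gamma \in \Gamma(k) \setminus \{\gamma_0\}$ with
$1 = a c^m x(\gamma) + c^{m+2} y(\gamma)$.
Each $\gamma$ allows only finitely many $c$.
\end{proof}

\begin{cor}\label{valued}
Let $k$ be an odd field with a non-trivial valuation, and let $p$ be an odd prime.
If some $a \in k$ is not a $p$-th power in the henselisation $k^{\mathrm{H}}$, then $k$ is large.
\end{cor}

\begin{proof}
Otherwise apply Lemma~\ref{pencil} with $m$ a power of $p$.
Then $X^m-a$ is irreducible over $k^{\mathrm{H}}$.
If $c \in k^*$ has large enough value, $h(c,X)$ also has an irreducible factor of degree $m$ over $k^{\mathrm{H}}$, by continuity of roots and Krasner's Lemma (see \cite{EP}).
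Choose such a $c$ for which $h(c,X)$ has no root in $k$.
Then $h(c,X)$ is irreducible over $k$ of even degree, a contradiction.
\end{proof}

\section{Elliptic curves over function fields}\label{sec-ell}

\subsection{Denef's method}

Fix $\ell \in \{2,3\}$.
We use an elliptic curve $E: y^\ell = f(x)$ over a number field $H$, with endomorphism ring $\calO$ defined over $H$.
\begin{itemize}
\item If $\ell=2$, then $\calO$ is the ring of integers of $\Q(\sqrt{-r})$ for a prime $r>3$ with $r \equiv 3 \bmod 4$. The field $H$ is the Hilbert class field, and $f$ is cubic.
\item If $\ell=3$, then $\calO = \Z[\mu_3]$, $H = \Q(\mu_3)$ and $f = x^2-1$.
\end{itemize}
In both cases $x: E \to \mathbb{P}^1$ is the quotient by $\mu_\ell \subseteq \calO^*$.
A non-zero $\alpha \in \calO$ acts by $(x,y) \mapsto (\phi_\alpha(x), \psi_\alpha(x) y)$ for certain $\phi_\alpha, \psi_\alpha \in H(X)$.
The same formula gives its action on every twist
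$$ E_d: \; d\,y^\ell = f(x). $$

\begin{prop}[Denef]\label{denef}
If $\xi$ is transcendental over $K \supseteq H$, then $E_{f(\xi)}(K(\xi))$ is the direct sum of $\calO \cdot (\xi,1)$ and a group killed by $\ell$.
\end{prop}

\begin{proof}
The argument of \cite[Lemma~3.1]{Den78} works for both values of $\ell$.
A point $(X(\xi),Y(\xi))$ corresponds to the $\mu_\ell$-equivariant morphism $(x,y) \mapsto (X(x), Y(x)y)$ from $E$ to itself.
This is an endomorphism followed by translation by a point fixed by $\mu_\ell$, and such a point is killed by $\ell$.
\end{proof}

Let $k \supseteq H$ and $d \in k^*$, and let $S \in E_d(k)$ have infinite order.
For $\alpha \in \calO$ of norm prime to $\ell$, comparing divisors and leading terms gives
\begin{equation}\label{u}
u_{\alpha,S}(X) := \frac{\phi_\alpha(X) - x(\alpha S)}{X - x(S)}
= c_\alpha^{-\ell} \prod_{0 \neq T \in E_d[\alpha]} \frac{X - x(S+T)}{X - x(T)},
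\end{equation}
where $c_\alpha \in H^*$ is the scalar by which $\alpha$ acts on the tangent space.
The product of the denominators is an $\ell$-th power in $H[X]$, since $\mu_\ell$ acts freely on the points $T$.

We can always obtain a point of infinite order on $E_d$ by an extension of $k$ of degree prime to $\ell$.
Indeed, for every $y \in \Z$ the polynomial $f(X) - dy^\ell$ has an irreducible factor of degree prime to $\ell$.
Moreover, $E_d$ has only finitely many torsion points of degree at most $3$ over the finitely generated field $H(d)$.

\subsection{Endomorphisms of prime degree}\label{sec-primes}

Call a set $\Lambda$ of prime elements of $\calO$ \emph{dense} if
$$ \limsup_{B \to \infty} \frac{\log B}{B^2}\, \#\{\lambda \in \Lambda : |\lambda| \leq B\} > 0. $$
If $\ell=2$, fix an odd integer $m_0$ prime to $r$, and let $\Lambda_0$ consist of the elements whose norm is a prime $q \equiv -1 \bmod 4m_0$.
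If $\ell=3$, require instead $q \equiv 4 \bmod 9$.
The set $\Lambda_0$ is dense by Chebotarev's theorem.
For $\ell=2$ this uses that $H$ is unramified outside $r$, hence linearly disjoint from $\Q(\mu_{4m_0})$.

\begin{lemma}\label{sums}
Let $\Lambda$ be dense and let $e \geq 1$ be an integer.
There is a finite set $C \subseteq \calO$ such that every element of $\calO$ has the form
$c + e(\lambda_1+\lambda_2-\lambda_3-\lambda_4)$ with $c \in C$ and $\lambda_i \in \Lambda$.
\end{lemma}

\begin{proof}
This is Schnirelmann's argument.
By the upper bound sieve in number fields (see \cite{Tat,Hux}), the number of ways to write $\beta \neq 0$ as a sum of two prime elements of absolute value at most $B$ is
$$ \ll \frac{B^2}{(\log B)^2} \prod_{\mathfrak{p} \mid \beta} \Big(1 + \frac{1}{\Nm \mathfrak{p}}\Big). $$
The square of the product has bounded mean over $0<|\beta| \leq 2B$.
By Cauchy--Schwarz, $\Sigma = \Lambda+\Lambda$ has positive upper density in $\calO$.
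So there is a finite maximal family of pairwise disjoint translates $c+\Sigma$.
Every other translate meets one of these, hence finitely many translates of $\Sigma-\Sigma$ cover $\calO$.
Now multiply by $e$ and add representatives of $\calO/e\calO$.
\end{proof}

The next lemma is an elliptic form of Gauss's factorisation of the cyclotomic polynomial over the quadratic subfield.

\begin{lemma}\label{gauss}
For each $\lambda \in \Lambda_0$ there is a $b_\lambda \in H^*$ with the following property.
For all $k$, $d$, $S$ as in \eqref{u} and all $n \geq 1$, the function $u_{\lambda^n,S}$ is a norm from $k(X)[Y]/(Y^\ell - b_\lambda d)$.
\end{lemma}

\begin{proof}
The group $G_k$ acts on $E_d[\lambda] \cong \mathbb{F}_q$ through a character $\rho_d$.
It is the product of $\rho_1$, which is defined over $H$, and the Kummer character of $d$, suitably normalised.
Since $(q-1)/\ell$ is an integer prime to $\ell$, the kernel of $\rho_d^{(q-1)/\ell}$ has fixed field $k((b_\lambda d)^{1/\ell})$, with $b_\lambda \in H^*$ independent of $d$.

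Suppose $\sigma \in G_k$ fixes $x(S+T)$, where $0 \neq T \in E_d[\lambda^n]$.
Then $S + \sigma T = \zeta(S+T)$ with $\zeta \in \mu_\ell$.
As $S$ has infinite order, $\zeta=1$ and $\sigma T = T$.
Some multiple of $T$ generates $E_d[\lambda]$, so $\rho_d(\sigma)=1$.
Thus $k(x(S+T))$ contains $(b_\lambda d)^{1/\ell}$.
It follows that each monic irreducible factor of the numerator in \eqref{u} is a norm.
The remaining factors are $\ell$-th powers.
\end{proof}

\section{First version of the Main Theorem}\label{sec-main1}

\subsection{The setting}\label{sec-setting}

Let $F_0$ be a function field in one variable with constant field $K$, and let $k$ be a relatively algebraically closed subfield of $K$.
Solutions will be constructed over $k$, while obstructions will be checked over $K$.
Note that an element of $k$ which is a $p$-th power in $K$ is one in $k$.
If $\ell=3$, we assume that $k$ is odd.

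By Section~\ref{sec-dioph} we may replace $K$ by a finite extension $K'$, and $F_0$ by $F_0K'$.
Then $k$ is replaced by its algebraic closure in $K'$.
This is a finite extension of $k$, and every finite extension of $k$ arises in this way.

So we may assume that $F_0$ has a rational place.
By Riemann--Roch there is a $Z_0 \in F_0$ whose degree $N$ is prime to $6$.
After a M\"obius transformation and a further extension of $K$, the places $Z_0=0$ and $Z_0=\infty$ split completely in $F_0$.
Put
$$ F = F_0(Z_0^{1/\ell}), \qquad Z = Z_0^{1/\ell}\big/\big(1+Z_0^{1/\ell}\big). $$
Then $[F:K(Z)] = N$.
For $\eps \in \{0,1\}$ there are $N$ places $v$ of $F$ above $Z=\eps$, and we write $v \mid \eps$.
Each has completion $K((Z-\eps))$ and ramification index $\ell$ over $F_0$.
From now on we identify $F$ with $F_0^\ell$, and ``diophantine'' means diophantine over $F_0$.

If $k$ is odd, there is a diophantine set $\calC$ with $k \subseteq \calC \subseteq K$.
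As in \cite{Koe}, use a curve whose genus exceeds the genus $g$ of $F$:
take the set of $c \in F$ such that $c^{2g+3}+1$ is a square in $F$.

If $\ell=2$, choose the prime $r \nmid m_0$ such that the Jacobian of $F$ has no elliptic factor over $\bar{K}$ with complex multiplication by $\Q(\sqrt{-r})$.
In both cases, extend $k$ so that it contains $H$.
For each $d \in k^*$ there is now a diophantine set between $E_d(k)$ and $E_d(K)$.
If $\ell=2$ it is $E_d(F)$, and if $\ell=3$ we require the coordinates to lie in $\calC$.
We call its elements \emph{constant points}.
Points are coded as $(x,y,1)$ or $(0,1,0)$.

\begin{mtheorem}\label{main1}
In this setting, let $\Lambda \subseteq \Lambda_0$ be dense, let $d \in k^*$, and let $R \in E_d(k)$ have infinite order.
Assume that there are a prime $p$ and diophantine sets $U_0, U_1 \subseteq F^*$ such that, for $\eps \in \{0,1\}$:
\begin{enumerate}[(a)]
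\item $p$ divides $v(u)$ for all $u \in U_\eps$ and all $v \mid \eps$;
\item if $\lambda \in \Lambda$, if $S \in E_d(k)$ has infinite order, if $\xi \in k[Z]$ has degree one, and if $u_{\lambda,S}(\xi)$ is a unit at $Z=\eps$, then $u_{\lambda,S}(\xi) \in U_\eps$.
\end{enumerate}
Then $\alpha \mapsto \alpha R$ is a diophantine model of $\calO$, and there is a diophantine model of $\Z$ over $F_0$.
\end{mtheorem}

The second assertion follows from the first, because $\Z$ is diophantine in $\calO$ by \cite{Den75}.
We prove the first assertion in the rest of this section.

\subsection{Evaluation at two places}

Let $S$ be a $k$-point of infinite order on $E_d$, or on another twist $E_{d'}$, with $x(S) \neq x(R)$.
Put
$$ \xi = x(R) + \big(x(S)-x(R)\big) Z. $$
The curve $E_{f(\xi)}$ has good reduction at $Z=0$ and $Z=1$.
By scaling $y$ we identify the two reductions with $E_d$ and $E_{d'}$, in such a way that $(\xi,1)$ reduces to $R$ and to $S$.

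For constant points $R'$ and $S'$ on these curves, let $\mathsf{A}(R,S;R',S')$ be the following diophantine condition:
$2R'$ and $2S'$ are non-zero, and there is a non-zero $Q \in E_{f(\xi)}(F)$ with
\begin{equation}\label{tests}
\frac{x(Q)-x(iR')}{\xi - x(iR)} \in U_0
\quad\text{and}\quad
\frac{x(Q)-x(iS')}{\xi - x(iS)} \in U_1
\qquad (i=1,2).
\end{equation}
Let $\calN \subseteq \calO$ be the finite set of sums of $N$ elements of $\mu_\ell$.
It does not contain $0$, since $\ell \nmid N$.

\begin{lemma}\label{eval}
If $\mathsf{A}(R,S;R',S')$ holds, then there are $\beta \in \calO$ and $n,n' \in \calN$ with
\begin{equation}\label{trace}
\ell n R' = \ell \beta R, \qquad \ell n' S' = \ell \beta S.
\end{equation}
Conversely, if $d'=d$ and $\lambda \in \Lambda$, then $\mathsf{A}(R,S;\lambda R,\lambda S)$ holds.
\end{lemma}

\begin{proof}
Let $v \mid 0$.
We have $v(\xi-x(R))=1$ and $v(\xi-x(2R))=0$, so (a) gives
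$$ v\big(x(Q)-x(R')\big) \equiv 1, \qquad v\big(x(Q)-x(2R')\big) \equiv 0 \pmod p. $$
These valuations differ, so $x(Q)$ has no pole at $v$.
The first one is therefore positive.
Hence $Q$ reduces at $v$ to $\zeta_v R'$ for some $\zeta_v \in \mu_\ell$.
In the same way it reduces to $\zeta_v S'$ at each $v \mid 1$.

By Proposition~\ref{denef}, the trace of $Q$ from $F$ to $K(Z)$ equals $\beta \cdot (\xi,1)$ up to a point killed by $\ell$.
Its reductions at $Z=0$ and $Z=1$ give \eqref{trace}, with $n = \sum_{v \mid 0} \zeta_v$ and $n' = \sum_{v \mid 1} \zeta_v$.

For the converse take $Q = \lambda \cdot (\xi,1)$.
The elements in \eqref{tests} are $u_{\lambda,iR}(\xi)$ and $u_{\lambda,iS}(\xi)$.
By \eqref{u} they are units at $Z=0$ and $Z=1$ respectively, so (b) applies.
\end{proof}

\subsection{The model of $\calO$}\label{sec-model}

Let $S \in \calO R$.
For constant points $R',S'$, let $\mathsf{B}(R',S,S')$ say that
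$$ \mathsf{A}(R,\,S+iR;\,R',\,S'+iR') $$
holds for every integer $i$ with $0 \leq i \leq (\#\calN)^2+4$ and $S+iR \notin \{0\} \cup \mu_\ell R$.
By Lemma~\ref{eval}, $\mathsf{B}(\lambda R,S,\lambda S)$ holds for all $\lambda \in \Lambda$.
Fix a positive integer $e$ which is divisible in $\calO$ by $\ell n$ for all $n \in \calN$.

\begin{lemma}\label{scalar}
If $\mathsf{B}(R',S,S')$ holds, then $(eR',eS') = (\alpha R,\alpha S)$ for some $\alpha \in \calO$.
\end{lemma}

\begin{proof}
At most four values of $i$ are excluded, so two values $i \neq j$ give the same pair $(n,n')$ in \eqref{trace}.
They also give the same $\beta$, because $R$ has infinite order.
Subtracting the two equations which involve $S'$, we find
$$ \ell n'(i-j)R' = \ell\beta(i-j)R = \ell n(i-j)R'. $$
If $n=n'$, then $\ell nS' = \ell\beta S$ and we take $\alpha = e\beta/n$.
Otherwise $R'$ is a torsion point.
Then $\beta=0$, so $eR' = e(S'+iR') = 0$ and we take $\alpha=0$.
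\end{proof}

Take $C$ as in Lemma~\ref{sums}.
Let $\mathsf{M}(R',S,S')$ say that there are constant points $R_i,S_i$ with $\mathsf{B}(R_i,S,S_i)$ for $i=1,\dots,4$, such that for some $c \in C$
$$ R' = cR + e(R_1+R_2-R_3-R_4), \qquad S' = cS + e(S_1+S_2-S_3-S_4). $$
By Lemmas~\ref{sums} and~\ref{scalar}, for $S \in \calO R$ this holds if and only if $(R',S') = (\alpha R,\alpha S)$ for some $\alpha \in \calO$.
So $\mathsf{M}(R',R,R')$ defines the set $\calO R$, and on this set $\mathsf{M}$ is the graph of multiplication.
Addition is given by the group law.
This proves Main Theorem~\ref{main1}. \qed

\section{The conditions of the Main Theorem}\label{sec-cond}

We keep the setting of Section~\ref{sec-setting}.
In Sections~\ref{sec-large}--\ref{sec-sylow} we assume that $k$ is odd, that $\ell=2$, that $p$ is an odd prime, and that $a \in k$ is not a $p$-th power.
Fix $\eps \in \{0,1\}$ and put $t = Z-\eps$.

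Let $\Omega$ be an algebraic extension of $k$.
A \emph{test for $\Omega$} is a diophantine set $U \subseteq F^*$ which satisfies condition (a) and contains every $u \in k(t)^*$ that is a unit at $t=0$ and has all its zeros and poles in $\mathbb{P}^1(\Omega)$.
If $E[\lambda] \subseteq E(\Omega)$ for all $\lambda \in \Lambda_0$, then by \eqref{u} a test for $\Omega$ satisfies condition (b), with $d=1$ and $\Lambda=\Lambda_0$.

\subsection{Large fields}\label{sec-large}

The following is essentially a case of Daans's theorem \cite{Daa}.
We give a direct proof.

\begin{prop}\label{large}
If $k$ is large, there is a test for $\bar{k}$.
\end{prop}

\begin{proof}
Let $W$ be the set of $z \in F$ such that $1+\delta t z^p$ is a norm from $F(a^{1/p})$ for some non-zero $\delta \in \calC$.
If $v \mid \eps$ and $v(z)<0$, then $v(1+\delta t z^p) = 1+pv(z)$.
So the elements of $W$ are integral at all $v \mid \eps$.

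Let $z = g/(t^p-a)^j$ with $g \in k[t]$ and $\deg g<pj$.
We claim that $z \in W$.
Consider the norm map from monic polynomials of degree $pj$ over $k(a^{1/p})$ to monic polynomials of degree $p^2j$ over $k$.
It is \'etale at $(t-a^{1/p})^{pj}$, because the conjugates of that polynomial are pairwise coprime.
Its pull-back along $\delta \mapsto (t^p-a)^{pj} + \delta t g^p$ is therefore a curve with a rational point at which it is \'etale over the $\delta$-line.
By largeness it has a rational point with $\delta \neq 0$, which proves the claim.

Every element of $k(t)$ regular at $t=0$ can be written as $z/(1+tz')$ with $z,z'$ of the above form.
So let $U$ be the set of $u$ such that both $u$ and $1/u$ have the form $z/(1+tz')$ with $z,z' \in W$.
\end{proof}

\subsection{Fields which are not large}

Here we construct a cover of the line which singles out $t=0$ from almost all other rational points.

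\begin{prop}\label{nonlarge}
If $k$ is not large, there is a test for $k$.
\end{prop}

\begin{proof}
Take $h$ as in Lemma~\ref{pencil}, with $m \geq 3$ a power of $p$.
Let $L = \prod L_i$ be the \'etale $k(t)$-algebra corresponding to the following Galois set:
all sets $I$ of roots of $h$ with $2 \leq \#I \leq m-1$.
It has two properties.

First, $L$ has a place of degree one above $t=c$ for almost all $c \in k$.
Indeed, $h(c,X)$ has even degree $m+1$, so it is reducible over the odd field $k$.
For almost all $c$ it is separable and has no linear factor.
It then has a factor of degree between $2$ and $m-1$.

Second, $L \otimes_{k(t)} K((t))$ is a product of unramified extensions of degree divisible by $p$.
Indeed, the Galois group of $K((t))$ acts on the roots of $h$ through the action of $G_K$ on the roots of $X(X^m-a)$.
The polynomial $X^m-a$ is irreducible over $K$ of $p$-power degree.
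So every Sylow $p$-subgroup of $G_K$ has orbits of lengths $1$ and $m$, and stabilises none of the sets $I$.

For an integer $D$ to be chosen below, let $U$ be the set of all elements
$$ \Nm(w)\, z^p\, A(t)/B(t), $$
where $w \in (L \otimes_{k(t)} F)^*$, $z \in F^*$, and $A,B$ are polynomials of degree at most $D$ with coefficients in $\calC$ and non-zero constant terms.
This set is diophantine, and it satisfies (a) by the second property.

Now let $u = \kappa \prod_c (t-c)^{e_c}$ with $\kappa \in k^*$ and all $c \in k^*$.
Modulo $p$-th powers we may assume $0 \leq e_c<p$.
The constant $\kappa$ and the exceptional $c$ of the first property contribute a polynomial $A$ of bounded degree.
Above every other $c$ choose a place of degree one, and count it with multiplicity $e_c$.
This gives an effective divisor $\Delta_i$ on each $L_i$.

Fix a place $\infty_i$ of $L_i$ above $t=\infty$.
By Riemann--Roch there is a $w_i \in L_i^*$ with divisor $\Delta_i + \Delta_i' - n_i\infty_i$, where $\Delta_i'$ is effective of degree bounded in terms of $L_i$ alone.
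With $w=(w_i)$ we get $u = \Nm(w) A/B$, for a polynomial $B \in k[t]$ of bounded degree.
By the second property, the power of $t$ in $B$ is a $p$-th power, and we absorb it into $z^p$.
Hence $u \in U$, for a $D$ which does not depend on $u$.
\end{proof}

\subsection{Finitely generated Sylow subgroups}\label{sec-sylow}

Suppose that a Sylow $p$-subgroup of $G_k$ is non-trivial and topologically finitely generated.
Let $\Omega$ be its fixed field and put $\calP = \Omega^{*p}$.
Then $\mu_p \subseteq \Omega$, and $\Omega^*/\calP$ is finite and non-trivial.
After a finite extension inside $\Omega$, we may assume that $k$ contains $\mu_p$ and a set $\calA \ni 1$ of representatives for $\Omega^*/\calP$.
We take $a \in \calA \setminus \{1\}$.

\begin{lemma}\label{ramsey}
For every finite $\Theta \subseteq \Omega$ there are $y \in \Omega$ and $c \in k$ such that $\Theta - y \subseteq \calP$ and $c-y \in \Omega^* \setminus \calP$.
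\end{lemma}

\begin{proof}
Suppose this fails for $\Theta$, where we may assume $\#\Theta \geq 2$.
If $\Theta \subseteq y+\calP$, then $y \notin k$, since otherwise $c=y+a$ would do.
Hence
\begin{equation}\label{forced}
\Theta \subseteq y+\calP \quad\Longrightarrow\quad k \subseteq y+\calP.
\end{equation}

For $A \subseteq \Omega$, let $\cl(A)$ be the intersection of all sets $y+b\calP$ with $y \in \Omega$ and $b \in \calA$ which contain $A$.
This is a closure operator which commutes with all affine bijections of $\Omega$.
Translating first by elements of $A$ and then by elements of $\cl(B)$, we find
$$ \cl(A) + \cl(B) \subseteq \cl(A+B). $$

Let $\Theta' = \bigcup_{b \in \calA} b\Theta$.
If $\Theta' \subseteq y+b\calP$, then $\Theta \subseteq y/b+\calP$, and \eqref{forced} gives $k = bk \subseteq y+b\calP$.
So $k \subseteq \cl(\Theta')$.
Let $e_1,\dots,e_n$ be a $k$-basis of $k_1 = k(\Theta)$, and put $\Theta'' = e_1\Theta' + \dots + e_n\Theta'$.
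This is a finite subset of $k_1$, and $k_1 \subseteq \cl(\Theta'')$.

Colour the elements of $k_1^*$ by their classes modulo $\calP$, and give $0$ its own colour.
Gallai's theorem (see \cite{GRS}) gives $z \in k_1$ and an integer $j \geq 1$ such that $z + j\Theta''$ is monochromatic.
Thus $\Theta'' \subseteq y+b\calP$ for some $b$, where $y=-z/j \in k_1$.
But then $y \in \cl(\Theta'') \subseteq y+b\calP$, which is absurd.
\end{proof}

The element $y$ has uncontrolled degree over $k$.
To bound it we use an argument of the type that Colliot-Th\'el\`ene and Coray \cite{CTC} and Salberger \cite{Sal} applied to zero-cycles.

\begin{lemma}\label{descent}
Let $L \supseteq \mu_p$ be a field and $u \in L^*$.
Let $g \in L[X]$ have degree $n$ and leading coefficient $g_n$, and assume that its irreducible factors have degrees divisible by $p$.
Suppose that $(g_n,u)$ is non-trivial, and that $(g(w),u)$ is trivial for some $w$ in an extension of $L$ of degree prime to $p$.
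Then this extension can be chosen of degree at most $pn$.
\end{lemma}

\begin{proof}
The symbol is already trivial over $L(w)$.
Let $h$ be the minimal polynomial of $w$ and $\delta$ its degree.
We may assume $\delta>pn$.
Let $\mathfrak{O}$ be the $L[X]$-algebra generated by $\mathbf{i},\mathbf{j}$ with $\mathbf{i}^p=g$, $\mathbf{j}^p=u$ and $\mathbf{j}\mathbf{i}=\zeta\mathbf{i}\mathbf{j}$, where $\zeta$ generates $\mu_p$.
It is free of rank $p^2$ on the monomials in $\mathbf{i}$ and $\mathbf{j}$, and $\mathfrak{O}/h\mathfrak{O} \cong M_p(L(w))$.

The matrices with zero first column have codimension $p\delta$ over $L$.
The elements of $\mathfrak{O}$ whose coordinates have degree at most $\delta/p$ form a space of dimension greater than $p\delta$.
So one of them, say $z \neq 0$, satisfies $h \mid \Nrd(z)$.
The reduced norm is the determinant of a $p \times p$ matrix with entries of degree at most $\delta/p+n$.
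Hence $\Nrd(z) = hh'$ with $\deg h' \leq pn$.

Over $L((1/X))$, the algebra is obtained from the division algebra $(g_n,u)$ by extension of scalars.
Therefore $\Nrd(z)$ is non-zero, of degree divisible by $p$.
So $p \nmid \deg h'$, and $h'$ has an irreducible factor $h_1$ whose degree and multiplicity are both prime to $p$.
By their degrees, $h_1$ divides neither $h$ nor $g$.
If $\mathfrak{O}/h_1\mathfrak{O}$ were a division algebra, the multiplicity of $h_1$ in $\Nrd(z)$ would be divisible by $p$.
So this algebra is split, and we replace $w$ by a root of $h_1$.
\end{proof}

\begin{prop}\label{sylow}
There is a test for $\Omega$.
\end{prop}

\begin{proof}
Put $\tau=1/t$.
For $b \in \{1,a\}$ and $u \in F^*$, let $\mathsf{C}_b(u)$ be the following diophantine condition.
There are $c \in \calC$, $b' \in \calA \setminus \{1\}$, an extension $F'/F$ of degree at most $p^3$ and prime to $p$, and $w \in F'$, such that
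$$ y := \frac{c}{1-b'w^p} \neq \tau \qquad\text{and}\qquad \big(b(\tau-y),\,u\big) \text{ is trivial over } F'. $$
Let $U$ consist of all $\kappa u$ with $\kappa \in \calC \setminus \{0\}$ such that $\mathsf{C}_1(u)$ and $\mathsf{C}_a(u)$ hold.

We first check (a).
Assume $\mathsf{C}_b(u)$ and let $v \mid \eps$.
Choose a place $v'$ of $F'$ above $v$ with local degree prime to $p$.
Then $b'$ is not a $p$-th power in its residue field, so $v'(1-b'w^p) \leq 0$ and $v'(y) \geq 0$.
Hence $(\tau-y)/\tau$ is a $p$-th power in the completion of $F'$.
So $(b\tau,u)$ is trivial over this completion, and therefore over $K((t))$.
Comparing $b=1$ and $b=a$, we see that $(a,u)$ is trivial over $K((t))$.
Thus $p \mid v(u)$.

It remains to prove $\mathsf{C}_b(u)$ for $u = \prod_\theta (\tau-\theta)^{e_\theta} \in k(\tau)$, where all $\theta$ lie in $\Omega$ and $\sum e_\theta=0$.
Apply Lemma~\ref{ramsey} to the set consisting of $0$ and the elements $b\theta$, and divide the resulting $y$ and $c$ by $b$.
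Then $b(\theta-y) \in \calP$ for all $\theta$.
Also $(y-c)/y = b'w^p$ with $b' \in \calA \setminus \{1\}$ and $w \in \Omega$, so $y = c/(1-b'w^p)$.

Consider $(b(\tau-y),u)$ over $\Omega(\tau)$.
Its residue at $\theta$ is a power of $b(\theta-y)$.
Its residue at $y$ is a power of $u(y) = \prod_\theta (b(\theta-y))^{e_\theta}$.
All of these lie in $\calP$, and $u$ is a $p$-th power in $\Omega((1/\tau))$.
So the symbol is trivial, and it is already trivial over an extension of $k(\tau)$ of degree prime to $p$.

If $(b\tau,u)$ is trivial over $k(\tau)$, then $\mathsf{C}_b(u)$ holds with $c=0$.
Otherwise apply Lemma~\ref{descent} to $L=k(\tau)$ and
$$ g(X) = b\,\big(\tau(1-b'X^p)-c\big)\,(1-b'X^p)^{p-1}. $$
This polynomial has degree $p^2$, and its irreducible factors have degree $p$.
Modulo $p$-th powers, its leading coefficient is $b\tau$ and its value at any $w$ is $b(\tau - c/(1-b'w^p))$.
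The lemma therefore gives $\mathsf{C}_b(u)$.
\end{proof}

\subsection{Extensions of degree $2$ and $3$}

We return to the general setting of Section~\ref{sec-setting}.

\begin{prop}\label{twist}
If $k^* \neq k^{*\ell}$, there is a diophantine model of $\Z$ over $F_0$.
\end{prop}

\begin{proof}
For $b \in F^*$ let $U(b)$ be the set of non-zero norms from $F[Y]/(Y^\ell-b)$.

Suppose first that $k^*/k^{*\ell}$ is finite.
Then all $b_\lambda$ in Lemma~\ref{gauss} lie in one class $b\,k^{*\ell}$ for $\lambda$ in some dense set $\Lambda \subseteq \Lambda_0$.
Choose $d$ with $bd \notin k^{*\ell}$.
After an extension of degree prime to $\ell$, there is a point of infinite order in $E_d(k)$.
Main Theorem~\ref{main1} applies with $p=\ell$ and $U_0=U_1=U(bd)$.

Now suppose that $k^*/k^{*\ell}$ is infinite.
We must then quantify over $b_\lambda$, and a wrong choice can make a test vacuous.
We will run the construction on many twists at once, so that a wrong choice cannot spoil all of them.

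\emph{The formulas.}
Fix a computable bijection $\nu: \Z \to \Z_{\geq 1}$.
We will code $n$ by $\pi^{\nu(n)}$ for a suitable $\pi \in \calO$.
With $\pi$ as an extra argument, the set of codes and the two graphs are recursively enumerable relations on $\calO$.
So they are diophantine over $\calO$, by \cite{Mat} and \cite{Den75}.
Translate their definitions by means of Section~\ref{sec-model}, with $\Lambda=\Lambda_0$.
Let $T$ bound the number of conditions ``$u \in U_\eps$'' in each of the three resulting formulas.
This number does not depend on $d$, $R$ or $\pi$.

Fix $\lambda_0 \in \Lambda_0$ and $s>2NT$.
Choose $d_0,\dots,d_s \in k^*$ in distinct classes modulo $k^{*\ell}$, with $b_{\lambda_0}d_j \notin k^{*\ell}$.
After an extension of degree prime to $\ell$, there are points $R_j \in E_{d_j}(k)$ of infinite order.
Their $x$-coordinates are distinct, since $f(x(R_j))$ has the class of $d_j$.

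\emph{Linking the twists.}
For $1 \leq j \leq s$, let $\mathsf{L}_j(R_0',R_j')$ be the condition $\mathsf{A}(R_0,R_j;R_0',R_j')$ with
$U_0 = U(b_{\lambda_0}d_0)$ and $U_1 = U(b_{\lambda_0}d_j)$, and with the extra requirement
$$ Q \in (\xi,1) + M \cdot E_{f(\xi)}(F). $$
The prime $M$ is chosen as follows.
Since $\ell \nmid N$, the element $f(\xi)$ is not an $\ell$-th power in $F\bar{K}$.
So $E_{f(\xi)}(F)$ is finitely generated, by the Lang--N\'eron theorem.
Its reductions at the places $v \mid 0$ generate a finitely generated $\calO$-module, in which $\ell R_0$ is not divisible by large primes.
The same holds for $\ell R_j$ and the places $v \mid 1$.
Take $M$ large enough for all $j$ and prime to $\lambda_0$.
Let $\pi$ be a positive power of $\lambda_0$ with $\pi \equiv 1 \bmod M$.

By Lemma~\ref{gauss}, $\mathsf{L}_j(\pi^nR_0,\pi^nR_j)$ holds for all $n \geq 1$.
Conversely, assume $\mathsf{L}_j(R_0',R_j')$.
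Condition (a) holds with $p=\ell$, so the proof of Lemma~\ref{eval} applies.
For $v,v' \mid 0$ the reductions of $Q$ satisfy $\zeta_{v'}Q(v) = \zeta_vQ(v')$.
So $(\zeta_{v'}-\zeta_v)R_0$ is divisible by $M$ in the module above, which forces $\zeta_v=\zeta_{v'}$.
The same holds above $1$.
Hence $n,n' \in N\mu_\ell$ in \eqref{trace}, and for $0 \neq \alpha \in \calO$ we obtain
\begin{equation}\label{link}
R_j' = \alpha R_j \quad\Longrightarrow\quad x(\ell N R_0') = x(\ell N\alpha R_0).
\end{equation}

\emph{The model.}
We claim that the injection $n \mapsto x(\ell N \pi^{\nu(n)} R_0)$ is a diophantine model.
Consider one of the three relations.
For each of its arguments $z$, we ask for constant points $R_0',\dots,R_s'$ with $z = x(\ell NR_0')$ and $\mathsf{L}_j(R_0',R_j')$ for all $j \geq 1$.
We further ask for $b_1,\dots,b_T \in F_0^*$ such that, for every $j \geq 1$, the points $R_j'$ satisfy the translated formula on $(E_{d_j},R_j)$.
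Here the $i$-th condition ``$u \in U_\eps$'' is read as ``$u \in U(b_id_j)$''.

If the relation holds, use the same elements of $\calO$ and $\Lambda_0$ as witnesses for all $j$.
The $i$-th condition then concerns one prime $\lambda$, independent of $j$.
By Lemma~\ref{gauss} it is satisfied with $b_i=b_\lambda$.

Conversely, suppose our formula holds.
Let $v$ be one of the $2N$ places above $0$ and $1$.
Since $b_i \in F_0$, we have $\ell \mid v(b_i)$.
So in the completion at $v$, the element $b_i$ is a constant times an $\ell$-th power.
For all $j$ with at most one exception, $b_id_j$ is not an $\ell$-th power there, and then $\ell \mid v(u)$ for all $u \in U(b_id_j)$.
As $s>2NT$, some $j \geq 1$ is not an exception for any pair $(i,v)$.
For this $j$, all the sets $U(b_id_j)$ satisfy (a).
By Section~\ref{sec-model}, the points $R_j'$ have the form $\pi^{\nu(n)}R_j$, with integers $n$ which satisfy the relation.
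Now \eqref{link} proves the claim.
\end{proof}

\subsection{Second version of the Main Theorem}

\begin{mtheorem}\label{main2}
Let $K$ be a field of characteristic zero.
Let $k$ be a relatively algebraically closed subfield, for instance $K$ itself, which is neither algebraically closed nor real closed.
Assume \emph{one} of the following conditions:
\begin{enumerate}[(i)]
\item Only finitely many primes divide the degrees of the finite extensions of $k \cap \bar{\Q}$. This holds if $\bar{\Q} \subseteq k$.
\item For some prime $p$, a Sylow $p$-subgroup of $G_k$ is infinite and topologically finitely generated.
\item $k$ has a non-trivial valuation whose henselisation is neither algebraically closed nor real closed. This holds if the value group is not divisible.
\item $k(\sqrt{-1})$ has a finite extension of degree divisible by $2$ or $3$.
\item $k$ is large.
\end{enumerate}
Then every function field over $K$ has a diophantine model of $\Z$ with coefficients in a finitely generated subfield $\calL_0$.
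In particular, HTP for that field with coefficients in $\calL_0$ has a negative answer.
\end{mtheorem}

\begin{proof}
A function field in $n \geq 2$ variables is a function field in one variable over $K(X_1,\dots,X_{n-1})$, and this field satisfies (iv).
So let $F_0$ be a function field in one variable.
Each hypothesis passes to finite extensions of $k$, by Section~\ref{sec-odd} and the theorem of Artin and Schreier.
We may thus assume that $K$ is the constant field of $F_0$ and that $\sqrt{-1} \in k$.

Suppose that (iv) holds.
Take $\ell=3$ if $k$ is odd and $\ell=2$ otherwise.
The Sylow $\ell$-subgroups of $G_k$ are infinite.
So after the preparations of Section~\ref{sec-setting} and one more finite extension, we have $k^* \neq k^{*\ell}$.
Proposition~\ref{twist} applies.

If (iv) fails, then $k$ is odd.
Take $\ell=2$.
Let $m_0$ be the product of the odd primes in case (i), the prime $p$ in case (ii), and $1$ otherwise.
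Make the preparations of Section~\ref{sec-setting}, and extend $k$ so that $E(k)$ has a point of infinite order.
By Main Theorem~\ref{main1}, it suffices to find tests for a field over which $E[\lambda]$ is rational for all $\lambda \in \Lambda_0$.
Recall that $G_k$ acts on $E[\lambda]$ through a group of order dividing $q-1$, and that $q-1$ is prime to $m_0$.

In case (ii), the Sylow $p$-subgroups therefore act trivially on $E[\lambda]$, and we use Proposition~\ref{sylow}.

In the other cases, a finite extension gives an odd prime $p$ and an $a \in k$ which is not a $p$-th power.
If $k$ is now large, we use Proposition~\ref{large}.
This settles (v).
It also settles (iii): there we can arrange that $a$ is not a $p$-th power in the henselisation, and then $k$ is large by Corollary~\ref{valued}.

There remains case (i) with $k$ not large.
The order of the image of $G_k$ in $\operatorname{Aut} E[\lambda]$ is odd, and it is the degree of an extension of $k \cap \bar{\Q}$.
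So all its prime factors divide $m_0$, and it equals $1$.
Hence $E[\lambda] \subseteq E(k)$, and we use Proposition~\ref{nonlarge}.
\end{proof}

\begin{remark}
One expects that conditions (i)--(v) can be dropped, but we have not proved this.
If $K$ is neither algebraically closed nor real closed and escapes the theorem, then $K(\sqrt{-1})$ is odd and not large.
Moreover, its absolute Galois group has infinitely many non-trivial Sylow subgroups up to conjugacy, none of them finitely generated.
We know no such field.
Its Galois group would be prosolvable by the Feit--Thompson theorem, and Bary-Soroker and Fehm \cite[Section~4]{BF} ask whether all infinite fields with prosolvable absolute Galois group are large.
A positive answer would thus remove the conditions.
Cases (i)--(iii) are proved here independently of that question.
\end{remark}

\section{Coefficient field}

For rational function fields we can prescribe $\calL_0$.

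\begin{theorem}\label{coeff}
Let $K_0 \subseteq K$ be finitely generated, and let $k$ be its algebraic closure in $K$.
If $k$ satisfies the hypotheses of Main Theorem~\ref{main2}, then HTP for $K(Z)$ with coefficients in $K_0(Z)$ has a negative answer.
\end{theorem}

\begin{proof}
In Section~\ref{sec-setting} we can take the given variable as $Z_0$.
Then $N=1$, the genus is zero, and all constant extensions come from $k$.
So the formulas of the model have coefficients in $K_0(\gamma,Z)$ for some $\gamma \in k$.
They are valid for every extension $K$ of $k$ in which $k$ is relatively algebraically closed.
In particular they stay valid when $\gamma$ is replaced by $\sigma\gamma$, for $\sigma \in \operatorname{Aut}(k/K_0)$.

Every $K_0$-embedding $k \to k$ is an automorphism.
By compactness, there is a finite extension $K_0(\gamma') \subseteq k$ containing $\gamma$, such that every $K_0$-embedding $K_0(\gamma') \to k$ agrees on $\gamma$ with an automorphism of $k$.
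Write $\gamma$ as a polynomial in $\gamma'$, and quantify existentially over a root of the minimal polynomial of $\gamma'$.
All its roots in $K(Z)$ lie in $k$.
This reduces HTP for $\Z$ to equations with coefficients in $K_0(Z)$.
\end{proof}

\begin{cor}\label{daans}
Let $K \supseteq \bar{\Q}$, and let $K_0 \subseteq K$ be finitely generated with $\bar{K}_0 \not\subseteq K$.
Then HTP for $K(Z)$ with coefficients in $K_0(Z)$ has a negative answer.
\end{cor}

If instead $\bar{K}_0 \subseteq K$, then by the Nullstellensatz an equation over $K_0(Z)$ is solvable in $K(Z)$ if and only if it is solvable in $\bar{K}_0(Z)$.
So the case excluded in the corollary is exactly the problem for $\C(Z)$.

\section{Examples}

\begin{example}
Let $K$ have a valuation whose value group is not $p$-divisible for some prime $p$.
By (iii), HTP has a negative answer for all function fields over $K$.
The residue characteristic and the cohomological dimensions are arbitrary.
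The case $p=2$ contains the main theorem of \cite{Dem}.
\end{example}

\begin{example}
Let $K \supseteq \bar{\Q}$, and let $T \in K$ have no $p$-th root in $K$ for some prime $p$.
By Corollary~\ref{daans}, HTP for $K(Z)$ has a negative answer with $\calL_0 = \Q(T,Z)$.
No valuation on $K$ is needed.
\end{example}

\begin{example}
Let $\sigma$ be any automorphism of $\bar{\Q}$ with $\sigma^2 \neq 1$, and let $K$ be its fixed field.
Then $G_K$ is infinite and procyclic, so (ii) holds.
HTP for $K(Z)$ has a negative answer with $\calL_0 = \Q(Z)$.
\end{example}

\begin{example}
The maximal abelian and the maximal solvable extension of $\Q$ satisfy (iv).
For both fields, HTP for the rational function field has a negative answer with $\calL_0 = \Q(Z)$, whether or not they are large.
\end{example}

\end{document}
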